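# Dirichlet data alone control eigenfunctions on negatively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galkowski and Zelditch proved a uniform lower bound for the Cauchy data of eigenfunctions on a curve in a negatively curved surface. We show that on almost every smooth curve the Dirichlet data and the Neumann data each satisfy this bound separately, with no exceptional subsequence of eigenfunctions. On analytic surfaces we also prove a subexponential lower bound for each of them on every non-geodesic analytic arc. In particular, on such a surface a curve that is nodal at arbitrarily high frequencies is a geodesic.

## 1. Introduction

Let $(M,g)$ be a closed connected surface of negative curvature. An eigenfunction solves $-\Delta u=\lambda^2u$. Put $h=\lambda^{-1}$ and $P_h=-h^2\Delta-1$. A *quasimode* is a sequence $u=u_h$, $h\to0$, with
$$\|u\|_{L^2(M)}=1,\qquad \|P_hu\|_{L^2(M)}=o\big(h/\log(1/h)\big).$$
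For an arc $H$ with unit normal $\nu$, let $B^*H=\{(x',\xi'):|\xi'|<1\}$, taken over the interior of $H$.

### Previous results

Dyatlov–Jin [DJ] and Dyatlov–Jin–Nonnenmacher [DJN] proved that every defect measure of a sequence of eigenfunctions has full support in $S^*M$. From their estimate Galkowski and Zelditch [GZ] deduced the following. If $H$ is smooth and $0\ne b\in C_c^\infty(B^*H)$, then every quasimode satisfies, for small $h$,
$$\|\mathrm{Op}_h(b)\,u|_H\|_{L^2(H)}+\|\mathrm{Op}_h(b)\,h\partial_\nu u|_H\|_{L^2(H)}\ge c>0. \tag{1.1}$$

Neither term can be dropped for all curves. On the axis of an isometric reflection, odd eigenfunctions have zero Dirichlet data and even ones have zero Neumann data. For a single term, the best results I know are these.

* On curves satisfying an asymmetry condition, Toth–Zelditch [TZ1] and Dyatlov–Zworski [DZ] obtain uniform lower bounds along a subsequence of density one. Toth and Zelditch [TZ2] ask whether the exceptional subsequence can be removed, even for the much weaker bound $\|u\|_{L^2(H)}\ge e^{-C\lambda}$, which they call *goodness*.
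* Jung [J] proved goodness for geodesic circles and closed horocycles on hyperbolic surfaces. Ghosh–Reznikov–Sarnak [GRS] have stronger bounds for Hecke–Maass forms on special curves. El-Hajj–Toth [ET] proved goodness of strictly convex analytic curves for quantum ergodic sequences in convex planar domains.
* On a flat torus, Bourgain–Rudnick [BR] showed that a curve that is nodal at arbitrarily high frequencies is a geodesic. Wu–Xiao [WX] recently showed that this fails for some analytic metrics on the torus.

### New results

Fix a smooth embedding $\Theta:[0,1]\times\mathbb R\to M$, for instance a tubular neighbourhood of any given arc. For real $f\in C^\infty[0,1]$, put $H_f=\{\Theta(s,f(s)):s\in[0,1]\}$.

We use the notion of "almost every" of Hunt–Sauer–Yorke [HSY]. A Borel subset of $C^\infty[0,1]$ is *shy* if some compactly supported probability measure vanishes on all of its translates. A set is *prevalent* if its complement lies in a shy set. Prevalent sets are dense, and countable intersections of prevalent sets are prevalent.

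**Theorem A.** For a prevalent set of $f\in C^\infty[0,1]$, the curve $H=H_f$ has the following properties.

1. For every $0\neq b\in C_c^\infty(B^*H)$ there are $C,h_0>0$ such that, for $h<h_0$, $u\in H^2(M)$ and *each* $j\in\{0,1\}$,
$$\|u\|_{L^2(M)}\le C\|\mathrm{Op}_h(b)(h\partial_\nu)^ju|_H\|_{L^2(H)}+C\frac{\log(1/h)}{h}\|P_hu\|_{L^2(M)}.$$
2. For every nonempty open $U\subset H$ there is $c>0$ such that every eigenfunction satisfies
$$\|u\|_{L^2(U)}\ge c\|u\|_{L^2(M)}.$$
3. For every quasimode and every $a\in C_c^\infty(B^*H\setminus\{\xi'=0\})$,
$$\langle \mathrm{Op}_h(a)h\partial_\nu u,h\partial_\nu u\rangle_{L^2(H)}-\langle \mathrm{Op}_h(a)(1+h^2\Delta_H)u,u\rangle_{L^2(H)}\to0 .$$

The main theorem of [GZ] bounds from below the sum of the two terms in part 3. Part 3 says that they are asymptotically equal. Nothing is assumed about multiplicities or equidistribution.

The second theorem has no genericity assumption.

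**Theorem B.** Let $(M,g)$ be real analytic, and let $H$ be a compact real analytic arc that is not a geodesic. For every $\varepsilon>0$, all normalized eigenfunctions with $\lambda\ge\lambda_0(H,\varepsilon)$ satisfy
$$\|u\|_{L^2(H)}\ge e^{-\varepsilon\lambda}\qquad\text{and}\qquad\|\partial_\nu u\|_{L^2(H)}\ge e^{-\varepsilon\lambda}.$$

**Corollary C.** Let $(M,g)$ be real analytic. A smooth arc on which eigenfunctions with arbitrarily large eigenvalues vanish is a geodesic. On a compact non-geodesic analytic arc, every eigenfunction with large $\lambda$ has $O(\lambda)$ zeros.

I do not know whether the uniform bound of Theorem A holds on every non-geodesic curve.

**Method.** As in [TZ1, DZ], the trace of $u$ is a sum of two waves, one arriving from each side of $H$. We show that their cross term tends to zero in operator norm on a whole spectral window. To do so we perturb $H$ randomly on two scales. Matrix concentration for the fine perturbation loses a factor $\sqrt{\log\lambda}$. Bérard's estimate recovers exactly this factor outside a subspace of small dimension. The coarse perturbation handles that subspace and supplies the remaining small constant.

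Theorem B builds on the observation in [ET] that restriction to a complexified curved arc acts as an FBI transform. We use the standard semiclassical calculus [Zw] throughout.

## 2. Local estimates

Use $\Theta$ as a chart with coordinates $(s,y)$. A *configuration* consists of an interior point $x_0$, a slope $k_*$, and covectors $\xi_\pm\in S^*_{x_0}M$ such that:

* $\xi_+$ and $\xi_-$ are linearly independent;
* $\xi_+(\partial_y)\ne\xi_-(\partial_y)$;
* neither of the geodesics they generate has slope $k_*$ at $x_0$.

Fix a configuration in Sections 2–4. After a translation and a shear, $x_0=0$ and $k_*=0$. This changes $f$ by a fixed affine function, which does not affect shyness.

Choose successively, each sufficiently small, a time $t_0<1$, a number $\eta>0$, and compact neighbourhoods $K_\pm\subset T^*M$ of $(x_0,\xi_\pm)$ lying over $\Omega=[-\eta,\eta]^2$. In particular, covectors of $K_+$ and $K_-$ over the same point are independent, and
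$$|\dot y|\ge c\gg\eta\quad\text{for }|t|\le2t_0\text{ along geodesics starting in }K_\pm\cap S^*M. \tag{2.1}$$
Fix a compact interval $I\subset[-\eta,\eta]$ and symbols $a_\pm\in C_c^\infty(\operatorname{int}K_\pm)$. Let $A_\pm$ be their left quantizations in the chart, so that $A_\pm u$ is supported in $\Omega$. In Sections 2–4, constants $C,c$ depend only on these data.

Let $P=\sqrt{-\Delta}$. Let $\Pi$ be its spectral projector for $[\lambda-1/\log\lambda,\lambda+1/\log\lambda]$, and let $V$ be the range of $\Pi$. Thus $\dim V\le C\lambda^2$. For measurable $E\subset I$ and $f:E\to\mathbb R$, define $B^E_\pm:V\to L^2(E)$ by
$$B_\pm^Eu(s)=(A_\pm u)(s,f(s)).$$
Define self-adjoint operators on $V$ by
$$N^E(f)=(B^E_+)^*B^E_++(B^E_-)^*B^E_-,\qquad X^E(f)=(B_-^E)^*B^E_++(B^E_+)^*B^E_- .$$
Both are additive in $E$. Our aim is to show that $\|X^I(f)\|\to0$.

Say that a self-adjoint $Y$ is *dominated* by $N\ge0$ if $|\langle Yu,v\rangle|\le\|N^{1/2}u\|\|N^{1/2}v\|$ for all $u,v$. This implies
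$$Y^2\le\|N\|N. \tag{2.2}$$
By Cauchy–Schwarz, $X^E$ is dominated by $N^E$.

Let $\mathcal F=\{f\in C^1(I):|f'|\le2\eta\}$. With $\varphi_t$ the unit speed geodesic flow, put, for compact $S$ in the chart,
$$\mathcal T_\pm(S)=\bigcup_{|t|\le t_0}\varphi_t(K_\pm\cap S^*_SM).$$

**Lemma 1.** The following hold for large $\lambda$, uniformly in $f\in\mathcal F$, intervals $J\subset I$, and unit vectors $u,v\in V$.

(a) $N^I\le C$ and $\operatorname{tr}N^J\le C\lambda|J|$.

(b) For some $C_0\ge1$ and all $1\le T\le\log\lambda$, the operator $N^J$ has at most $\lambda|J|^2e^{C_0T}$ eigenvalues larger than $C/T$.

(c) Let $\beta\in C_c^\infty(T^*M)$ equal $1$ near $\mathcal T_\pm(S)$. If the graph of $f$ over $E$ lies in $S$, then
$$\|B^E_\pm u\|\le C\|\mathrm{Op}_h(\beta)u\|+o(1).$$
Only the $o(1)$ depends on $S$ and $\beta$.

(d) For any measurable $E\subset I$ and $f_1:E\to\mathbb R$, the function $R(p,q)=\langle X^E(f_1+p+qs)u,v\rangle$ satisfies
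$$\iint_{|q|\le1}|R|^2\,dp\,dq\le \frac C\lambda,\qquad \Big|\frac1{2w}\int_{-w}^wR(p,0)\,dp\Big|\le \frac{C}{w\sqrt\lambda}\quad(0<w\le1).$$

*Proof.* Take $\chi\in\mathcal S(\mathbb R)$ with $\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset(t_0/2,t_0)$, and put $\chi_\lambda=\chi(\lambda-P)$. Every unit $u\in V$ equals $\chi_\lambda u'$ with $\|u'-u\|=o(1)$. By the short-time parametrix [S1, §5.1], the kernel of $A_\pm\chi_\lambda$ is
$$\lambda^{1/2}e^{i\lambda d(x,z)}b_\pm(x,z;\lambda)+O(\lambda^{-\infty}). \tag{2.3}$$
Here $d$ is the distance, and $b_\pm$ is bounded in $C^\infty$ and supported where $t_0/2\le d\le t_0$ and $(x,d_xd)\in K_\pm$.

(a) The null direction of the mixed Hessian of $d(x,z)$ is the direction of the geodesic from $z$. By (2.1), chords of the graph of $f$ are uniformly transverse to it. So for $x=(s,f(s))$ and $x'=(s',f(s'))$, on the support of the amplitudes,
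$$|\nabla_z(d(x,z)-d(x',z))|\ge c|s-s'|.$$
All $z$-derivatives of this phase are $O(|s-s'|)$. Integration by parts bounds the kernel of $A_\pm\chi_\lambda\chi_\lambda^*A_\pm^*$ on the graph by $C\lambda(1+\lambda|s-s'|)^{-2}$. Schur's test gives
$$\|(A_\pm\chi_\lambda u')(s,f(s))\|_{L^2(I)}\le C\|u'\|\qquad(u'\in L^2(M)), \tag{2.4}$$
with $C$ bounded by a seminorm of $a_\pm$. The bound on the diagonal gives the trace estimate.

(b) Choose an even Schwartz function $\theta\ge1_{[-1,1]}$ with compactly supported Fourier transform. Then
$$\Pi\le2|\chi|^2(\lambda-P)\,\theta(T(\lambda-P)).$$
Write $\theta(T\,\cdot)=m_0+m_1$, where $\hat m_0$ is the Fourier transform of $\theta(T\,\cdot)$ times a fixed real even cutoff equal to $1$ on $[-3,3]$. This gives $B_\pm^J(B_\pm^J)^*\le L_0+L_1$, with $L_0,L_1$ self-adjoint on $L^2(J)$.

Since $|m_0|\le C/T$, estimate (2.4) gives $\|L_0\|\le C/T$.

The Fourier transform of $|\chi|^2m_1$ has uniformly bounded derivatives and is supported in $2\le|t|\le CT$. For such a multiplier in nonpositive curvature, Bérard's estimate ([Be]; [S2, §3.6]) says that the kernel of $(|\chi|^2m_1)(\lambda-P)$ is $O(\lambda^{1/2}e^{CT})$ on $M\times M$. Since $\sup_x\int|A_\pm(x,z)|\,dz\le C$, we get $\|L_1\|_{HS}^2\le \lambda|J|^2e^{CT}$.

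Thus $L_1$ has at most $T^2\lambda|J|^2e^{CT}$ eigenvalues above $1/T$. The min-max principle gives (b).

(c) By (2.3) and nonstationary phase, $A_\pm\chi_\lambda(1-\mathrm{Op}_h(\beta))u'=O(\lambda^{-\infty})$ pointwise on $S$. Apply (2.4) to $\mathrm{Op}_h(\beta)u'$.

(d) Put $G=A_+u\,\overline{A_-v}$. We first show that $\|G\|_{L^2(\mathbb R^2)}\le C$.

Insert (2.3) in both factors, and write $z=(r,\vartheta)$, $z'=(r',\vartheta')$ in geodesic polar coordinates at $x_0$. Fix $r,r'$. At $x=x_0$, the mixed Hessian of $d(x,z)-d(x,z')$ in $x$ and $(\vartheta,\vartheta')$ has columns $-\vartheta^\perp$ and $\vartheta'^\perp$. It is nondegenerate because $\xi_+,\xi_-$ are independent. Hörmander's $L^2$ theorem for nondegenerate oscillatory integrals [S1, §2.1] gives a factor $\lambda^{-1}$, which cancels the prefactor $\lambda$. Integrating in $r,r'$ proves the bound.

Let $\zeta$ be dual to $y$. Since $\xi_+(\partial_y)\neq\xi_-(\partial_y)$, the part of $G$ with $|\zeta|\le c\lambda$ is $O(\lambda^{-\infty})$ in $L^2$. By Cauchy–Schwarz it contributes negligibly to both estimates, so we discard it.

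Put $\tilde G(s,y)=1_E(s)G(s,f_1(s)+y)$. It has norm at most $C$ and frequencies $|\zeta|\ge c\lambda$. The function $R$ is a sum of two terms of the form $R_1(p,q)=\int\tilde G(s,p+qs)\,ds$. The Fourier transform of $R_1$ in $p$ is $\hat{\tilde G}(-q\zeta,\zeta)$. Hence
$$\iint|R_1|^2\,dp\,dq=\frac1{2\pi}\iint|\hat{\tilde G}(\zeta',\zeta)|^2\,\frac{d\zeta'\,d\zeta}{|\zeta|}\le \frac C\lambda.$$
Also $R_1(\cdot,0)$ has $L^2$ norm at most $C$ and frequencies $|\zeta|\ge c\lambda$. The Fourier transform of $(2w)^{-1}1_{[-w,w]}$ is at most $(w|\zeta|)^{-1}$, so Plancherel's theorem gives the second estimate. ∎

## 3. Closed geodesics and a coarse partition

Put $\mathfrak m_\pm(S)=\sup_\mu\mu(\mathcal T_\pm(S))$, where $\mu$ ranges over flow-invariant probability measures on $S^*M$. By weak-* compactness,
$$\sup_\mu\mu(E_k)\downarrow\sup_\mu\mu(E)\quad\text{whenever compact sets }E_k\text{ decrease to }E. \tag{3.1}$$
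Defect measures of unit vectors in $V$ are invariant probability measures, so
$$\limsup_{\lambda\to\infty}\|\mathrm{Op}_h(\beta)\Pi\|^2\le\sup_\mu\int|\beta|^2d\mu. \tag{3.2}$$

**Lemma 2.** For $\tau>0$, the set $\Sigma_\pm(\tau)=\{x:\mathfrak m_\pm(\{x\})\ge\tau\}$ lies in finitely many geodesic segments satisfying (2.1). The set $\Sigma_+(\tau)\cap\Sigma_-(\tau)$ is finite.

*Proof.* Let $E=K_\pm\cap S_x^*M$. On $\mathcal T_\pm(\{x\})\cong E\times[-t_0,t_0]$, an invariant probability measure has the form $\mu_E\times dt$.

Let $t_E$ be the first return time to $E$. Orbit segments from $E$ up to their first return are disjoint, so $\int t_E\,d\mu_E\le1$. By the Cartan–Hadamard theorem, at most $n(T)$ directions have $t_E\le T$, with $n(T)$ independent of $x$. An atom of $\mu_E$ of mass $w$ lies on a closed orbit of period at most $1/w$.

If no closed orbit of period at most $L$ meets $E$, it follows that
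$$\mu_E(E)\le 1/T+n(T)/L.$$
Choose $T$ and then $L$ large. Then every $x\in\Sigma_\pm(\tau)$ lies on a closed geodesic of length at most $L$ whose direction at $x$ is in $K_\pm$. There are finitely many such geodesics, and they have finitely many transverse intersections and self-intersections. ∎

Below, distances are Euclidean in the chart and graphs are taken over $I$.

**Lemma 3.** Given $\tau,\delta>0$, there is a finite set $Z$ such that for each $\rho>0$ there are $m$ and $\lambda_0$ with the following property.

Divide $I$ into $m$ intervals $J_a$ of length $r=|I|/m\le\rho/10$. Let $\lambda\ge\lambda_0$, and let $f_0\in\mathcal F$ have graph at distance at least $\rho/2$ from $Z$. Then there are a set of *good* indices $a$ and operators $D_a$ on $V$ with
$$m^{-1}\le D_a\le C\tau,\qquad\sum_{a\text{ good}}D_a\le C, \tag{3.3}$$
such that every $f\in\mathcal F$ with $|f-f_0|\le r$ satisfies
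$$N^{J_a}(f)\le D_a\quad(a\text{ good}),\qquad\Big\|\sum_{a\text{ not good}}X^{J_a}(f)\Big\|\le\delta .$$

*Proof.* Cover $\Sigma=\Sigma_+(\tau)\cup\Sigma_-(\tau)$ by $n_0\geq 1$ segments as in Lemma 2. Let $\tau'=c(\delta/n_0)^2$ with $c$ small, and put $Z=\Sigma_+(\tau')\cap\Sigma_-(\tau')$.

By (3.1), the compact set $\{x\in\Omega:\operatorname{dist}(x,Z)\ge\rho/4\}$ is covered by the interiors of finitely many closed discs $S$ with $\min_\pm\mathfrak m_\pm(S)<\tau'$. By (2.1), the points of a graph from $\mathcal F$ within $2r_1$ of one segment form a set of diameter at most $Cr_1$. Choose $r_1$ so that $Cr_1$ is less than a Lebesgue number of this cover.

Using (3.1) and compactness again, choose $m\ge1/\tau$ so large that $10r\le\min(r_1,\rho)$, and that every $r\times4r$ rectangle at distance at least $r_1$ from $\Sigma$ has $\mathfrak m_\pm<\tau$ for both signs.

Choose rectangles $R_a=J_a\times[j_ar,(j_a+4)r]$, with $j_a\in\mathbb Z$, containing the strip $|y-f_0(s)|\le r$ over $J_a$. Call $a$ good if $\operatorname{dist}(R_a,\Sigma)\ge r_1$.

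Over the other intervals, the graph of $f$ is within $2r_1$ of $\Sigma$. Its part in $\Omega$ therefore splits into $n_0$ pieces, each inside one of the discs. For such a piece, lying over a set $E$, Lemma 1(a),(c) and (3.1)–(3.2) give
$$\|X^E\|\le2\|B_+^E\|\|B_-^E\|\le C\sqrt{\tau'}$$
for large $\lambda$. The sum over the pieces is at most $\delta$.

By (2.1), the times at which one geodesic segment meets $\bigcup R_a$ lie in an interval of length $Cr$. So the compact sets $\mathcal T_+(R_a)\cup\mathcal T_-(R_a)$ have overlap at most $C$. For good $a$, choose $0\le\beta_a\le1$ equal to $1$ near this set. Take the supports so small that they still have overlap at most $C$ and that $\sup_\mu\int\beta_a^2\,d\mu\le3\tau$. Put
$$D_a=C\,\Pi\,\mathrm{Op}_h(\beta_a)^*\mathrm{Op}_h(\beta_a)\,\Pi+m^{-1}.$$
Lemma 1(c), (3.2) and the bounded overlap give the required properties for large $\lambda$. Only finitely many families $(R_a\cap\Omega)_a$ occur, so $\lambda_0$ can be chosen independently of $f_0$. ∎

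## 4. Random perturbation of the curve

We use two inequalities of Tropp [Tr, Theorems 1.1 and 1.2] for operators on $V$. If $0\le S_a\le R$ are independent and $\|\sum\mathbb ES_a\|\le\mu_0\le t$, then
$$\mathbb P\Big(\Big\|\sum S_a\Big\|\ge t\Big)\le\dim V\,(e\mu_0/t)^{t/R}. \tag{4.1}$$
If $S_i$ are fixed and self-adjoint, and $\sigma_i$ are independent uniform signs, then
$$\mathbb P\Big(\Big\|\sum\sigma_iS_i\Big\|\ge t\Big)\le2\dim V\,\exp\Big(-\frac{t^2}{2\|\sum S_i^2\|}\Big). \tag{4.2}$$

A *random function* will mean a finite linear combination of elements of $C^\infty[0,1]$ with independent coefficients uniform in $[-1,1]$.

**Proposition 4.** Let $n\ge1$ and $0<\delta\le\eta/2$. There is a finite set $Z$ such that, for every $\rho>0$, there are $k_0\ge1$ and independent random functions $F_0$ and $F_k$ ($k\ge k_0$) with the following properties.

* Always $\|F_0\|_{C^n}+\sum_{k\ge k_0}\|F_k\|_{C^n}\le\delta$.
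* For every smooth $f_0$, every $k\ge k_0$ and every $\lambda\in[2^k,2^{k+1})$, the function $f=f_0+F_0+F_k$ satisfies
$$\mathbb P\big(|f'|\le\eta\text{ on }I,\ \operatorname{dist}(\operatorname{graph}f,Z)\ge\rho,\ \|X^I(f)\|>\delta\big)\le\lambda^{-3}.$$

*Proof.* Put $\epsilon=1/(8n)$. Let $\tau\in(0,1)$ be small; it is fixed at the end in terms of $\epsilon$ and $\delta$ only. Apply Lemma 3 with $\tau$ and $\delta/2$ to obtain $Z$, and then $m$, $r$ and the $J_a$.

In this proof, constants in $O(\cdot)$ and the meaning of "large $\lambda$" may depend on all these parameters, but not on $f_0$. Constants $C$ depend on none of them.

**Step 1: the perturbation.** Choose smooth $\Psi_a$ equal to $1$ on $J_a$ and to $0$ on $J_b$ for $|a-b|\ge2$. Put
$$F_0=\alpha\sum_a(p_a+q_as)\Psi_a(s).$$
For large $k$, subdivide the $J_a$ into equal intervals $I_i$ of length $\ell\in[2^{-\epsilon k-1},2^{-\epsilon k}]$, numbered consecutively. Let $\psi_i$ be rescaled translates of one bump function, equal to $1$ on $I_i$ and to $0$ on $I_j$ for $|i-j|\ge2$. Put
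$$F_k=w\sum_i\omega_i\psi_i,\qquad w=2^{-k/4}.$$
The coefficients $p_a,q_a,\omega_i$ are independent and uniform in $[-1,1]$.

We have $\|F_k\|_{C^n}=O(w\ell^{-n})=O(2^{-k/8})$. Choose $\alpha$ small and $k_0$ large, so that the sum of all the $C^n$ norms is at most $\min(\delta,r)$.

The event in the proposition is empty unless $|f_0'|\le3\eta/2$ on $I$ and the graph of $f_0$ is at distance at least $\rho/2$ from $Z$. Assume both. Then always $f\in\mathcal F$, and Lemma 3 applies. The intervals that are not good contribute at most $\delta/2$.

Split the union of the good intervals into four sets according to the parities of $a$ and $i$. Let $E$ be one of them. It suffices to show that $X=X^E(f)$ has norm at most $\delta/8$, except with probability $O(\lambda^{-10})$.

Let $\mathcal A$ be the set of good indices of the chosen parity. Condition on all coefficients other than $p_a,q_a$ ($a\in\mathcal A$) and $\omega_i$ ($I_i\subset E$). On $I_i\subset E\cap J_a$ we then have
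$$f=\tilde f+\alpha(p_a+q_as)+w\omega_i$$
with $\tilde f$ fixed. So the operators $X_a=X^{E\cap J_a}(f)$, $a\in\mathcal A$, are independent. Each is dominated by the deterministic operator $D_a$. By Lemma 1(d),
$$\mathbb E|\langle X_au,v\rangle|^2\le C\alpha^{-2}\lambda^{-1}\|u\|^2\|v\|^2. \tag{4.3}$$
For $\mathcal J\subset\mathcal A$, write $X_{\mathcal J}=\sum_{a\in\mathcal J}X_a$. Always $\|X_{\mathcal J}\|\le C$.

**Step 2: subspaces of small dimension.** We claim that for any fixed orthogonal projection $Q$ of rank at most $\lambda^{1-\epsilon/2}$,
$$\mathbb P\big(\|X_{\mathcal J}Q\|^2>C\tau/\epsilon\big)=O(\lambda^{-13}). \tag{4.4}$$

Let $Q_a$ be the orthogonal projection onto $D_a^{1/2}\operatorname{Ran}Q$, and put $W_a=X_aD_a^{-1/2}Q_a$. Then $X_aQ=W_aD_a^{1/2}Q$. By Cauchy–Schwarz and (3.3),
$$\|X_{\mathcal J}Q\|^2\le\Big\|\sum_{a\in\mathcal J} W_aW_a^*\Big\|\,\Big\|\sum_{a\in\mathcal J} D_a\Big\|\le C\Big\|\sum_{a\in\mathcal J} W_aW_a^*\Big\|.$$
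Domination gives $\|W_a\|^2\le\|D_a\|\le R:=C\tau$.

Let $(e_l)$ be an orthonormal basis of $\operatorname{Ran}Q_a$. By (4.3) and $D_a\ge m^{-1}$,
$$\mathbb E\|W_a^*v\|^2=\sum_l\mathbb E|\langle X_aD_a^{-1/2}e_l,v\rangle|^2\le Cm\alpha^{-2}\lambda^{-\epsilon/2}\|v\|^2 .$$
Thus $\|\sum\mathbb EW_aW_a^*\|=O(\lambda^{-\epsilon/2})$. Inequality (4.1) with $t=30R/\epsilon$ gives (4.4).

**Step 3: decoupling.** Choose $\mathcal J\subset\mathcal A$ uniformly at random, and let $\mathcal J^c=\mathcal A\setminus\mathcal J$. Then $X_{\mathcal J}=\frac12(X+\sum\sigma_aX_a)$ and $X_{\mathcal J^c}=\frac12(X-\sum\sigma_aX_a)$, with independent signs $\sigma_a$. Expanding gives
$$8\,\mathbb E_{\mathcal J}\,X_{\mathcal J^c}X_{\mathcal J}X_{\mathcal J^c}=X^3-X\sum X_a^2-\sum X_a^2\,X+\sum X_aXX_a .$$
By (2.2) and (3.3), $\|\sum X_a^2\|\le C\tau$. Also $\|\sum X_aXX_a\|\le\|X\|\,\|\sum X_a^2\|$. Therefore
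$$\|X\|^3\le8\max_{\mathcal J}\|X_{\mathcal J^c}X_{\mathcal J}X_{\mathcal J^c}\|+C\tau. \tag{4.5}$$

Fix $\mathcal J$ and put $W=X_{\mathcal J^c}$. From now on $i$ ranges over the intervals $I_i\subset E\cap\bigcup_{a\in\mathcal J}J_a$. Put $Y_i=X^{I_i}(f)$ and $N_i=N^{I_i}(f)$. The operator $W$ is independent of this whole family. Introduce new independent signs $\sigma_i$, and put
$$S=\sum_iWY_iW=WX_{\mathcal J}W,\qquad\tilde S=\sum_i\sigma_iWY_iW.$$
Since $\sum N_i\le C$, we always have $\|\sum\sigma_iY_i\|\le C$ and $\|\tilde S\|\le C$.

**Step 4: the estimate for $\tilde S$.** Condition on the coefficients belonging to $\mathcal J$, so that the $Y_i$ and $N_i$ are fixed. Put $T=\epsilon\log\lambda/(4C_0)$.

Let $Q$ project onto the span of all eigenvectors of all $N_i$ with eigenvalue larger than $C/T$. By Lemma 1(b), for large $\lambda$,
$$\operatorname{rank}Q\le C\ell^{-1}\cdot\lambda\ell^2e^{C_0T}\le\lambda^{1-\epsilon/2}.$$
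The operators $N_i'=(1-Q)N_i(1-Q)$ satisfy $N_i'\le C/T$. Let $Q_i$ be the spectral projection of $N_i'$ for $(T^{-2},\infty)$. By Lemma 1(a),
$$\operatorname{rank}Q_i\le C\lambda\ell T^2\le\lambda^{1-\epsilon/2},\qquad N_i'\le \frac CTQ_i+T^{-2}.$$

Apply (4.4) to $W$ and to these $O(\lambda^\epsilon)$ projections. Except with probability $O(\lambda^{-12})$,
$$\|QW\|^2\le C\tau/\epsilon\quad\text{and}\quad\|Q_iW\|^2\le C\tau/\epsilon\ \text{ for all }i.$$
Fix such a $W$, and put $\tilde Y_i=W(1-Q)Y_i(1-Q)W$. Then
$$\Big\|\tilde S-\sum\sigma_i\tilde Y_i\Big\|\le C\|QW\|\le C\sqrt{\tau/\epsilon}.$$
The operator $\tilde Y_i$ is dominated by $WN_i'W$. For large $\lambda$ we have $\|WN_i'W\|\le C\tau/(\epsilon T)$, and $\sum WN_i'W\le C$. By (2.2),
$$\Big\|\sum\tilde Y_i^2\Big\|\le\frac{C\tau}{\epsilon^2\log\lambda}.$$
Now apply (4.2). With $t=C_1\sqrt\tau/\epsilon$ and $C_1$ a large constant independent of $\tau$ and $\epsilon$, we obtain
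$$\mathbb P(2\|\tilde S\|>t)=O(\lambda^{-10}). \tag{4.6}$$

**Step 5: removing the signs.** Let $\mathbb E'$ be expectation in the fine coefficients $\omega_i$ belonging to $\mathcal J$. Lemma 1(d) gives
$$\|\mathbb E'S\|\le Cw^{-1}\lambda^{-1/2}\le C\lambda^{-1/4}.$$
Given all other coefficients, the summands $WY_iW$ are independent. The standard symmetrization inequality, for the convex increasing function $x\mapsto(x-t)_+$, gives
$$t\,\mathbb P(\|S-\mathbb E'S\|>2t)\le\mathbb E(\|S-\mathbb E'S\|-t)_+\le\mathbb E(2\|\tilde S\|-t)_+ .$$
The right side is $O(\lambda^{-10})$ by (4.6) and $\|\tilde S\|\le C$. So $\|S\|\le3t$ except with probability $O(\lambda^{-10})$.

There are at most $2^m$ sets $\mathcal J$. By (4.5), $\|X\|^3\le C\sqrt\tau/\epsilon$ except with probability $O(\lambda^{-10})$. Fix $\tau$ so that this bound is at most $(\delta/8)^3$. Finally, increase $k_0$ so that the total exceptional probability is at most $\lambda^{-3}$. ∎

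Let $\Lambda=\{\sqrt j:j=2,3,\dots\}$, so that $\sum_{\lambda\in\Lambda}\lambda^{-3}<\infty$.

**Proposition 5.** The set of $f\in C^\infty[0,1]$ with $|f'|\le\eta$ on $I$ and $\limsup_{\Lambda\ni\lambda\to\infty}\|X^I(f)\|>0$ is shy.

*Proof.* The set is Borel, since $X^I(f)$ is continuous in $f$ for each $\lambda$.

For each $n$, apply Proposition 4 with $\delta_n=2^{-n}\eta$ to obtain $Z_n$. Take $\rho_n=2^{-n}/(1+\#Z_n)$, and obtain thresholds $k_n$ and random functions $F_{n,0},F_{n,k}$. We may take the $k_n$ strictly increasing and all the functions independent. With a further independent constant $\omega$, uniform in $[-1,1]$, put
$$F=\omega+\sum_{n\ge1}\Big(F_{n,0}+\sum_{k_n\le k<k_{n+1}}F_{n,k}\Big).$$
The $n$-th block is a finite sum of smooth functions and has $C^n$ norm at most $\delta_n$. So the series converges in $C^\infty$, uniformly in the coefficients, and the law of $F$ has compact support.

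Fix any smooth $f_*$ and put $f=f_*+F$. We work on the event that $|f'|\le\eta$ on $I$.

Integrating in $\omega$, the probability that the graph of $f$ passes within $\rho_n$ of $Z_n$ is at most $C2^{-n}$. Almost surely this happens for only finitely many $n$.

For large $\lambda\in\Lambda$, define $k$ and $n$ by $2^k\le\lambda<2^{k+1}$ and $k_n\le k<k_{n+1}$. Condition on everything except $F_{n,0}$ and $F_{n,k}$, and apply Proposition 4. By the Borel–Cantelli lemma, almost surely $\|X^I(f)\|\le\delta_n$ for all large $\lambda\in\Lambda$. Since $n\to\infty$ with $\lambda$, the result follows. ∎

## 5. Proof of Theorem A

**The prevalent set.** Each configuration has a neighbourhood consisting of the configurations $(x,k,\xi_+,\xi_-)$ with $|k-k_*|<\eta$ and $(x,\xi_\pm)\in\operatorname{int}K_\pm$. Countably many of these neighbourhoods cover all configurations.

For each of them, apply Proposition 5 to every $I$ with rational endpoints, and to the pairs $(a_+,a_-)$ and $(ia_+,a_-)$ with $a_\pm$ in countable dense sets. We obtain a prevalent set of $f$ such that, in each of these local settings,
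$$|f'-k_*|\le\eta\text{ on }I\quad\Longrightarrow\quad\|(B_-^I)^*B_+^I\|\to0\quad(\Lambda\ni\lambda\to\infty). \tag{5.1}$$
By (2.4) and density, this holds for all $a_\pm\in C_c^\infty(\operatorname{int}K_\pm)$. Fix such an $f$, and put $H=H_f$.

**The two waves.** Let $u$ be a quasimode. Its Cauchy data are $O(h^{-1/2})$ by the trace theorem. Changing $h$ by a factor $1+O(h^2)$ preserves the quasimode condition and changes the boundary terms in Theorem A by $o(1)$. So we may assume $h^{-1}\in\Lambda$.

Use Fermi coordinates $(x',x_n)$ along $H$. For $a\in C_c^\infty(T^*M)$ supported in $\{\xi_n\ne0\}$, we have the standard transversal restriction estimate (see [Ta])
$$\|\mathrm{Op}_h(a)v|_H\|_{L^2(H)}\le C\|v\|+Ch^{-1}\|P_hv\|. \tag{5.2}$$

If $a$ vanishes on $S_H^*M$, then $a=x_na_1+(|\xi|^2-1)a_2$ with $a_1,a_2\in C_c^\infty$. The calculus and the trace theorem then give $\mathrm{Op}_h(a)u|_H=O(h^{1/2})$. Thus $\mathrm{Op}_h(a)u|_H$ depends, up to $o(1)$, only on $a|_{S^*_HM}$.

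For $b\in C_c^\infty(B^*H)$, put $u_\pm(b)=\mathrm{Op}_h(a_\pm)u|_H$. Here $a_\pm$ is supported in $\{\pm\xi_n>0\}$ and equals $b(x',\xi')$ on that half of $S_H^*M$. These functions are bounded in $L^2(H)$ by (5.2).

By ellipticity, the part of $u$ with $|\xi|\ge2$ is $O(h)$ in $H_h^2$, so its Cauchy data are $O(h^{1/2})$. With $q=\sqrt{1-|\xi'|^2}$, the calculus therefore gives, up to $o(1)$ in $L^2(H)$,
$$\begin{gathered}\mathrm{Op}_h(b')u_\pm(b)=u_\pm(bb'),\qquad\mathrm{Op}_h(b)u|_H=u_+(b)+u_-(b),\\ \mathrm{Op}_h(b)\,h\partial_\nu u|_H=i\big(u_+(qb)-u_-(qb)\big).\end{gathered} \tag{5.3}$$

We claim that for $b,b'$ supported in $\{0<|\xi'|<1\}$,
$$\langle u_+(b),u_-(b')\rangle_{L^2(H)}\to0. \tag{5.4}$$

By a partition of unity and (5.3), we may assume that both symbols are supported near one point $(x',\xi')$. Its lifts $\xi_\pm=(\xi',\pm q)$, together with the slope of $H$, form a configuration. Indeed, they are independent because $q\xi'\ne0$. They are transverse to $H$. Their difference is a nonzero conormal vector, so it does not annihilate $\partial_y$.

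Hence we may take $a_\pm$ in one of our local settings, supported over an interval $I$ on which $|f'-k_*|\le\eta$. We absorb the arclength factor into $a_+$.

The spectral theorem gives $\|u-\Pi u\|=o(1)$ and $\|P_h(u-\Pi u)\|=o(h)$. By (5.2) we may replace $u$ by $\Pi u$. Then (5.4) follows from (5.1).

**Part 3.** Take a real $b'\in C_c^\infty(\{0<|\xi'|<1\})$ equal to $1$ near $\operatorname{supp}a$. Inserting $\mathrm{Op}_h(b')$ on both sides of each quadratic form costs $O(h^\infty)$. By (5.3) and (5.4), each of the two terms equals
$$\sum_\pm\langle u_\pm(aq^2),u_\pm(b')\rangle+o(1).$$

**Part 1.** If the inequality fails, there is a quasimode with $\mathrm{Op}_h(b)(h\partial_\nu)^ju|_H\to0$. Choose $b_1\not\equiv0$ compactly supported in $\{b\ne0,\ \xi'\neq0\}$. Applying $\mathrm{Op}_h(b_1q^{-j}/b)$ and using (5.3), we get
$$u_+(b_1)+(-1)^ju_-(b_1)\to0.$$
By (5.4), both $u_\pm(b_1)$ tend to zero. By (5.3), so do $\mathrm{Op}_h(b_1)u|_H$ and $\mathrm{Op}_h(b_1)h\partial_\nu u|_H$. This contradicts (1.1).

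**Part 2.** For large eigenvalues, apply part 1 with $b$ supported over $U$. Finitely many eigenspaces remain. So it suffices to show that, for prevalent $f$, no nonzero eigenfunction vanishes on a subarc of $H_f$.

Fix an eigenspace with basis $\phi_1,\dots,\phi_d$, and an interval $J$ with rational endpoints. Nodal sets have measure zero, so by induction on $d$ we have $\det(\phi_k(x_l))\ne0$ for almost every $(x_l)\in M^d$. By Fubini's theorem there are distinct $s_1,\dots,s_d\in J$ such that $\det(\phi_k(\Theta(s_l,y_l)))\neq0$ for almost every $(y_l)\in\mathbb R^d$.

Perturbing the values $f(s_l)$ independently shows that the set of $f$ with $\det(\phi_k(\Theta(s_l,f(s_l))))=0$ is shy. Removing these countably many shy sets completes the proof. ∎

## 6. Analytic curves

We recall two standard facts about Grauert tubes ([GS], [BdM]; see [Ze]).

First, $(x,v)\mapsto\exp_x(iv)$ is a diffeomorphism from a neighbourhood of the zero section of $TM$ onto a neighbourhood of $M$ in its complexification. The function $\Phi(\exp_x(iv))=|v|$ satisfies $\Phi(z)^2=-\frac14d^2(z,\bar z)$.

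Second, normalized eigenfunctions with $\lambda\ge1$ extend holomorphically to a fixed such neighbourhood, where
$$|u(z)|+|du(z)|\le C\lambda^Ce^{\lambda\Phi(z)}. \tag{6.1}$$

### Proof of Theorem B

Let $\gamma$ parametrize $H$ by arclength, with $0$ an interior point where the geodesic curvature $\kappa$ is nonzero. Let $U=u\circ\gamma$ in the Dirichlet case and $U=(\partial_\nu u)\circ\gamma$ in the Neumann case. Suppose that $\|U\|_{L^2}<e^{-\varepsilon\lambda}$ along a sequence of eigenfunctions with $\lambda\to\infty$. We will show that a defect measure of this sequence does not have full support, contradicting [DJN].

**Step 1: smallness in the complex domain.** On the real axis $U'$ is polynomially bounded in $\lambda$. Hence $|U|\le e^{-\varepsilon\lambda/2}$ on a real interval around $0$ for large $\lambda$. Also $|U|\le e^{C\lambda}$ on a fixed complex disc. The two-constants theorem gives a disc $D$ centred at $0$, independent of $\lambda$, such that
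$$|U|\le1\quad\text{on }D. \tag{6.2}$$

**Step 2: transversality.** For small nonreal $\zeta$, write $\gamma(\zeta)=c_\zeta(i\tau)$. Here $c_\zeta$ is a real unit speed geodesic, continued holomorphically, and $\tau=\Phi(\gamma(\zeta))>0$. We claim that for $\zeta=it$ with $t>0$ small, the complex curves $\gamma$ and $c_\zeta$ are transverse at this point.

Suppose they are tangent. In Fermi coordinates $(s,y)$ along $H$, the geodesic is then a graph $y=Y(s)$ with $Y(it)=Y'(it)=0$. The geodesic equation gives $Y''=\pm\kappa(s)+O(|Y|+|Y'|)$. Hence
$$|Y(-it)|=2|\kappa(0)|t^2+O(t^3)\neq0.$$
But both curves are real, so complex conjugation gives $Y(-it)=0$. This proves the claim.

Fix such a small $t$ with $it\in D$. The tube minus $M$ is a product of $SM$ with a $\tau$-interval, and the complexified geodesics are tangent to $\partial_\tau$ and to the geodesic vector field. Transversality therefore implies that
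$$(\zeta,r)\mapsto(c_\zeta(r),\dot c_\zeta(r))\in SM\ \text{ is a local diffeomorphism at }(it,0)\in\mathbb C\times\mathbb R. \tag{6.3}$$
All estimates below are uniform for $\zeta$ near $it$. Write $z=\gamma(\zeta)$.

**Step 3: a Gaussian beam.** Take Fermi coordinates $(x_1,x_2)$ along $c_\zeta$, so that $c_\zeta(x_1)=(x_1,0)$ and $z=(i\tau,0)$. Solve
$$g(d\psi,d\psi)=1,\qquad\psi(0,x_2)=\tfrac i2x_2^2,\qquad\partial_1\psi(0)=1$$
holomorphically on a polydisc. Its size is independent of $t$, so we may assume it contains $z$. We have
$$\psi=x_1+\tfrac12m(x_1)x_2^2+O(x_2^3),\qquad m(0)=i.$$
Fix a large $N$. Solving finitely many transport equations gives a holomorphic function $v=e^{i\lambda\psi}\sum_j\lambda^{-j}a_j$ with $a_0(0)=1$ and $(\Delta+\lambda^2)v=O(\lambda^{-N})e^{i\lambda\psi}$.

Consider the holomorphic one-form $\omega(u,v)=u*dv-v*du$. It satisfies $d\omega=u(\Delta+\lambda^2)v\,d\mathrm{vol}$. With $\Psi=\Phi-\operatorname{Im}\psi$, estimate (6.1) gives
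$$\omega=O(\lambda^Ce^{\lambda\Psi}),\qquad d\omega=O(\lambda^{C-N}e^{\lambda\Psi}), \tag{6.4}$$
where the exponent $C$ is independent of $N$.

The first variation formula gives $d^2(x,x')=(x_1-x_1')^2+O(|x_2|^2+|x_2'|^2)$. Therefore $\Phi^2=(\operatorname{Im}x_1)^2+O(|x_2|^2)$. It follows that $\Psi$ and $d\Psi$ vanish on $\{x_2=0\}$ near $z$.

For real $\sigma,y$, the analytic function $\Phi^2(i\sigma,y)-\sigma^2$ is divisible by $y^2$. It is also divisible by $\sigma^2$, because $\Phi^2\ge0$ vanishes on $M$. So $\Phi(i\sigma,y)=\sigma(1+O(y^2))$ for $\sigma\ge0$. Provided $t$ was chosen small and $y_0$ is small,
$$\Psi(i\sigma,y)\le-y^2/4\qquad(0\le\sigma\le\tau,\ |y|\le y_0).$$

By transversality, the complexification of $H$ is near $z$ a graph $x_1=\beta(x_2)$ with $\beta(0)=i\tau$. Move the real contour $\Gamma_0=\{(0,y):|y|\le y_0\}$ first to $\{(i\tau,y)\}$, and then linearly to $\Gamma=\{(\beta(y),y)\}$.

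Near $z$ and for real $y$, the function $\Psi(x_1,y)/y^2$ is continuous. After decreasing $y_0$, we therefore have $\Psi\le-y^2/8$ throughout both homotopies, and $\Gamma\subset\gamma(D)$. The paths traced by the endpoints contribute exponentially small terms. Stokes' theorem and (6.4) give
$$\int_{\Gamma_0}\omega(u,v)=\int_\Gamma\omega(u,v)+O(\lambda^{C-N}). \tag{6.5}$$

**Step 4: reflection.** Transversality means that $\partial_\nu\psi(z)\ne0$. So near $z$ there is a second holomorphic solution $\tilde\psi$ of the eikonal equation, with $\tilde\psi=\psi$ and $\partial_\nu\tilde\psi=-\partial_\nu\psi$ on the complexified $H$.

Construct an approximate solution $\tilde v$ with phase $\tilde\psi$, to the same accuracy as $v$. Choose the initial values of its amplitudes on the complexified $H$ so that

* $\tilde v=v$ there, in the Dirichlet case;
* $\partial_\nu(v-\tilde v)=O(\lambda^{-N})e^{i\lambda\psi}$ there, in the Neumann case.

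The second condition can be solved recursively because $\partial_\nu\psi\ne0$.

Decrease $y_0$ so that $\Gamma$ is close to $z$ and $\operatorname{Im}\psi\ge\tau/2$ on $\Gamma$. Along $\Gamma$,
$$\omega(u,v-\tilde v)=\pm\big(u\,\partial_\nu(v-\tilde v)-(v-\tilde v)\,\partial_\nu u\big)ds.$$
The term containing $U$ is exponentially small by (6.2). The other term is zero or $O(\lambda^{C-N})$. So we may replace $v$ by $\tilde v$ on the right of (6.5).

Put $\tilde\Psi=\Phi-\operatorname{Im}\tilde\psi$. It equals $\Psi$ on $\Gamma$. Since $d\Psi(z)=0$,
$$d\tilde\Psi(z)=\operatorname{Im}d(\psi-\tilde\psi)(z)\ne0.$$
Choose a constant vector $e\in\mathbb C^2$ with $\partial_e\tilde\Psi\le-1$ near $z$. For $y_0$ and $\theta_0$ small, we have $\tilde\Psi\le-y^2/8-\theta$ on $\Gamma+\theta e$, $0\le\theta\le\theta_0$. Stokes' theorem now gives $\int_\Gamma\omega(u,\tilde v)=O(\lambda^{C-N})$.

Thus $\int_{\Gamma_0}\omega(u,v)=O(\lambda^{C-N})$. One more application of Stokes' theorem, in the real domain, gives
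$$\int_{\{x_1\}\times[-y_0,y_0]}\omega(u,v)=O(\lambda^{C-N})\qquad\text{for small real }x_1. \tag{6.6}$$

**Step 5: a hole in the defect measure.** The integrand in (6.6) is $u\,\partial_1v-v\,\partial_1u$ times a smooth nonvanishing density. Inserting a cutoff in $x_2$ equal to $1$ near $0$ causes an exponentially small error.

For small real $r$ and $p$, multiply (6.6) by
$$\lambda^{-1}e^{-i\lambda r}e^{i\lambda p(x_1-r)-\lambda(x_1-r)^2/2}$$
and by a cutoff in $x_1$. Integrate in $x_1$, and integrate by parts to remove $\partial_1u$. We obtain
$$\mathcal Bu(\zeta,r,p):=\int e^{i\lambda\phi}\,b\,u\,dx=O(\lambda^{C-N}),\qquad\phi=\psi-r+p(x_1-r)+\tfrac i2(x_1-r)^2 .$$
At $x=(r,0)$ we have $\phi=0$ and $d_x\phi=(1+p)\,dx_1$. The leading term of the amplitude $b$ there is a nonzero multiple of $(2+p)a_0$. Moreover $\operatorname{Im}\phi\ge c|x-(r,0)|^2$.

By (6.3), the covectors $-(1+p)\,dx_1$ at $c_\zeta(r)$ are parametrized diffeomorphically by $(\zeta,r,p)$. They fill an open set $\mathcal O\subset T^*M$ that meets $S^*M$.

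So $\lambda^{3/2}\mathcal B$ is an FBI transform with elliptic amplitude on $\mathcal O$. For such a transform and $0\le\chi\in C_c^\infty(\mathcal O)$, the operator $\lambda^3\mathcal B^*\chi\mathcal B$ is pseudodifferential, with principal symbol $\chi$ times a positive function [WZ]. Taking $N>C+2$, we conclude that every defect measure of our sequence vanishes on $\mathcal O$. This contradicts [DJN]. ∎

### Proof of Corollary C

Suppose that eigenfunctions with arbitrarily large eigenvalues vanish on a smooth arc whose curvature is not identically zero. We may take them real. The singular points of the nodal set of any one of them are isolated. By the implicit function theorem, the arc therefore contains an analytic subarc with nonzero curvature. This contradicts Theorem B.

Toth and Zelditch [TZ2] proved that a lower bound $\|u\|_{L^2(H)}\ge e^{-C\lambda}$ on an analytic curve implies that $u$ has $O(\lambda)$ zeros on it. Theorem B supplies this bound for all large $\lambda$. ∎
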